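\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\Tor{\operatorname{Tor}}
\def\im{\operatorname{im}}
\def\tr{\operatorname{tr}}

\begin{document}

\title[Virtual fibering over tori]{Virtual fibering over tori and the strict Hopf conjecture for special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed aspherical $n$-manifold whose fundamental group virtually embeds in a right-angled Artin group. We prove that a finite cover of $M$ fibers, in the sense of mod 2 homology, over a torus of some dimension $r\ge 0$, with a fiber of nonzero Euler characteristic. If $r\ge 2$, then $\pi_1(M)$ contains $\Z^2$. This gives the strict form of the Hopf conjecture for cubulated hyperbolic groups in all dimensions: $(-1)^k\chi(M)>0$ when $n=2k$. It also describes the case of equality in general. For $n=4$, we find that $\chi(M)=0$ if and only if a finite cover of $M$ is homotopy equivalent to a surface bundle over the $2$-torus.
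\end{abstract}

\maketitle

\section{Introduction}

Bestvina, Kapovich and Kleiner \cite{BKK} introduced the \emph{action dimension} of a group, the least dimension of a contractible manifold on which it acts properly. It was computed for many right-angled Artin groups (RAAGs) in \cite{ADOS}, and for many other Artin groups in \cite{Le} and \cite{DLS}. Behind these computations is a conjecture of Davis and Okun \cite{DO}: a nonzero $i$-th $L^2$-Betti number forces the action dimension to be at least $2i$. For the fundamental group of a closed aspherical manifold $M$ this is the Singer conjecture, and in dimension $2k$ it implies $(-1)^k\chi(M)\ge 0$. In negative curvature, the Hopf conjecture asks for the strict inequality $(-1)^k\chi(M)>0$. A vanishing theorem alone cannot give this. One has to understand when the lower bound on the action dimension is attained.

The strict inequality is known for negatively curved $4$-manifolds \cite{Chern} and for negatively curved K\"ahler manifolds \cite{Gromov}. The Singer conjecture was proved for right-angled Coxeter groups in dimensions at most 4 in \cite{DO} (see \cite{AOS26} for a mod 2 approach), and for all $4$-manifolds in the recent preprint \cite{OAI}. In dimension 3, the vanishing of $L^2$-homology is explained by Agol's virtual fibering theorem \cite{Agol08,Agol13}. Kielak \cite{Kielak} and Fisher \cite{Fisher} proved an algebraic version of that theorem, which was applied to Poincar\'e duality groups in \cite{FIK}. In this paper we show that, for virtually special groups, the whole difference between the dimension and the $L^2$ lower bound comes from fibering over a torus.

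Some terminology is needed. We call a group \emph{special} if it embeds in a finitely generated RAAG. Coxeter groups are virtually special \cite{HW}. So are \emph{cubulated} hyperbolic groups, that is, those acting properly and cocompactly on a CAT(0) cube complex \cite{Agol13}.

Put $\F=\Z/2$. Unless stated otherwise, the properties $FP$ and $FP_i$, Poincar\'e duality and Euler characteristics are taken over $\F$. A group $G$ \emph{fibers over $\Z^r$ with fiber $K$} if there is an exact sequence
$$1\to K\to G\to \Z^r\to 1$$
with $K$ of type $FP$. A special group $H$ has mod 2 $L^2$-Betti numbers $\beta_i(H)$, whose definition is recalled in Section \ref{sec:rings}. For a virtually special group $G$, put
$$j(G)=\max\{\,i \mid \beta_i(H)\ne0 \text{ for some special subgroup } H\le G\,\}.$$
Thus $2j(G)$ is the lower bound for the action dimension which the mod 2 form of the Davis--Okun conjecture draws from the subgroups of $G$.

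\begin{theorem}\label{thm:main}
Let $G$ be a virtually special Poincar\'e duality group of dimension $n$. Put $j=j(G)$ and $r=n-2j$. Then $r\ge0$, and the following hold.
\begin{enumerate}
\item A finite index subgroup of $G$ fibers over $\Z^r$. The fiber $K$ is a Poincar\'e duality group of dimension $2j$, and $(-1)^j\chi(K)>0$.
\item If $r\ge2$, then $G$ contains $\Z^2$.
\end{enumerate}
\end{theorem}

Since $r$ has the parity of $n$, in even dimensions there is either no fibering at all or a fibering over $\Z^2$. This gives the main application.

\begin{corollary}\label{cor:hopf}
Let $M$ be a closed aspherical $2k$-manifold with virtually special fundamental group. Then exactly one of the following holds.
\begin{enumerate}
\item $(-1)^k\chi(M)>0$.
\item $\chi(M)=0$, the group $\pi_1(M)$ virtually fibers over $\Z^2$, and it contains $\Z^2$.
\end{enumerate}
In particular, if $\pi_1(M)$ is hyperbolic and cubulated, then $(-1)^k\chi(M)>0$.
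\end{corollary}

In dimension 4 the second alternative becomes a classification.

\begin{corollary}\label{cor:four}
Let $M$ be a closed aspherical $4$-manifold with virtually special fundamental group. Then $\chi(M)=0$ if and only if a finite cover of $M$ is homotopy equivalent to a surface bundle over $T^2$.
\end{corollary}

\begin{corollary}\label{cor:hyp}
Let $M$ be a closed aspherical $n$-manifold, $n\ge2$, whose fundamental group $G$ is hyperbolic and cubulated. Put $k=\lfloor n/2\rfloor$.
\begin{enumerate}
\item If $n$ is odd, then $G$ virtually fibers over $\Z$ with a fiber $K$ satisfying $(-1)^k\chi(K)>0$. If $n$ is even, then $G$ does not virtually fiber over $\Z$.
\item $G$ has a subgroup of type $FP_{k-1}$ which is not of type $FP_k$. In particular, $G$ is incoherent for $n=4,5$.
\end{enumerate}
\end{corollary}

All of our arguments use specialness, and they do not settle the Hopf conjecture for arbitrary negatively curved manifolds. The fibering in Theorem \ref{thm:main} is only homological and only mod 2. Remark \ref{rem:sharp} explains why neither restriction can be removed.

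\medskip
The proof has three steps. The first shows that the mod 2 $L^2$-homology of a special Poincar\'e duality group lies in the middle dimension. We apply Steenrod's cup-$i$ products to a cocycle with values in a division ring whose tensor square has no higher homology. (Detecting classes by their squares in characteristic 2 is also the idea of \cite{PP}, for face rings.) We need this for duality groups over $\F$, and not only for manifolds, because our fibers need not be finitely presented.

The second step shows that, as long as the fiber is $L^2$-acyclic, the rank of the base can be increased. We apply the theorem of Kielak and Fisher to a complex induced from the fiber. The process must stop, and by the first step it stops at a fiber with nonzero Euler characteristic.

The third step is an algebraic form of Nielsen fixed point theory, in the spirit of Stallings' proof of Gottlieb's theorem \cite{Stallings}. A power of one monodromy has nonzero Lefschetz number. The other monodromies permute its finitely many essential fixed point classes, and this produces commuting elements.

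Section \ref{sec:rings} collects the facts about division rings. Sections \ref{sec:PD}, \ref{sec:fiber} and \ref{sec:trace} carry out the three steps. The theorem and its corollaries are deduced in Section \ref{sec:proofs}.

\section{Special groups and their division rings}\label{sec:rings}

Unadorned tensor products are over $\F$ and carry the diagonal action.

\subsection{Special groups}
A RAAG has a finite-dimensional classifying space. It is residually torsion-free nilpotent \cite{DK}, and hence bi-orderable. It is virtually RFRS in the sense of \cite{Agol08}. It is also \emph{poly-free}, meaning that it has a finite subnormal series with free quotients \cite{HS}. All of these properties pass to subgroups, so they hold for special groups.

\subsection{The division ring}
Let $G$ be special and choose a bi-ordering. The formal series on $G$ with coefficients in $\F$ and well-ordered support form a division ring. Let $\D_G$ be the division subring generated by $\F G$. We use the following standard facts.

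\begin{enumerate}
\item[(D1)] For $H\le G$ we have $\D_H\subset\D_G$, and the multiplication map $\D_H\otimes_{\F H}\F G\to\D_G$ is injective, because distinct cosets are disjoint. If $H$ is normal, the image is a crossed product $\D_H*(G/H)$.
\item[(D2)] By (D1), $\D_G$ is Hughes-free. By Hughes' uniqueness theorem \cite{Hughes}, it does not depend on the ordering, and $g\mapsto g^{-1}$ extends to an anti-automorphism of $\D_G$.
\item[(D3)] $\D_G$ is the universal division ring of fractions of $\F G$ \cite[Corollary 1.3]{JZ}. In particular, the rank over $\D_G$ of a matrix over $\F G$ is at least the rank over $\F$ of its augmentation.
\end{enumerate}

\subsection{Betti numbers}
\begin{dfn}
The \emph{mod 2 $L^2$-Betti numbers} of a special group $G$ are
$$\beta_i(G)=\dim_{\D_G}\Tor_i^{\F G}(\D_G,\F)\in\{0,1,2,\dots,\infty\}.$$
\end{dfn}
By (D2) and linear duality over $\D_G$, the conditions $\beta_i(G)=0$, $H_i(G;\D_G)=0$ and $H^i(G;\D_G)=0$ are equivalent.

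\begin{lemma}\label{lem:betti}
Let $G$ be special and $N\le G$.
\begin{enumerate}
\item If $N$ has finite index, then $\beta_i(N)=[G:N]\,\beta_i(G)$.
\item If $N$ is normal, $G/N\cong\Z^s$ and $\beta_i(N)=0$, then $\beta_i(G)=0$.
\item If $G$ is of type $FP$, then $\chi(G)=\sum_i(-1)^i\beta_i(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we may assume that $N$ is normal. Put $S=\D_N*(G/N)$. By (D1), $\Tor_i^{\F G}(S,\F)=\Tor_i^{\F N}(\D_N,\F)$. In case (1), $S$ is a domain of finite dimension over $\D_N$, so $S=\D_G$. In case (2), $S$ is a Noetherian domain and $\D_G$ is its Ore localization, which is flat. Both statements follow.

For (3), let $e$ be an idempotent matrix over $\F G$. The ranks of $e$ and $1-e$ add up to the size of $e$, over $\D_G$ as well as over $\F$. By (D3) the two ranks of $e$ therefore agree. Apply this to the terms of a finite projective resolution.
\end{proof}

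\subsection{Tensor products}
\begin{proposition}\label{prop:tor}
Let $G$ be special and let $X,Y$ be left $\D_G$-modules. Then $H_i(G;X\otimes Y)=0$ for all $i>0$.
\end{proposition}
\begin{proof}
We have $H_i(G;X\otimes Y)=\Tor_i^{\F G}(X,Y)$, where $X$ is made into a right module by inversion. By (D2), this right module is a direct sum of copies of $\D_G$. So it suffices to prove
\begin{equation}\label{eq:epi}
\D_G\otimes_{\F G}Y=Y,\qquad \Tor_i^{\F G}(\D_G,Y)=0\quad(i>0).
\end{equation}

We use induction on the length of a poly-free series, starting from the trivial group. Let $N$ be a normal subgroup for which \eqref{eq:epi} is known and such that $G/N$ is free. Put $S=\D_N*(G/N)$. If $P_*$ is a free $\F G$-resolution of $Y$, then
$$S\otimes_{\F G}P_*=\D_N\otimes_{\F N}P_*$$
is a free $S$-resolution of $Y$, by induction. Hence $\Tor^{\F G}_*(\D_G,Y)=\Tor_*^S(\D_G,Y)$.

A crossed product of a division ring with a free group is a free ideal ring, so $S$ is hereditary. By (D1), applied to subgroups containing $N$, the ring $\D_G$ is a Hughes-free division ring of fractions of $S$. It is therefore the universal one \cite{Lewin,JZ}, which is the universal localization of $S$ at the full matrices \cite[Chapter 7]{Cohn}. For a universal localization we have $\D_G\otimes_S\D_G=\D_G$ and $\Tor_1^S(\D_G,\D_G)=0$ \cite[Chapter 4]{Schofield}. The higher Tor groups vanish because $S$ is hereditary. Since $Y$ is a direct sum of copies of $\D_G$, this proves \eqref{eq:epi}.
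\end{proof}

\section{Poincar\'e duality groups}\label{sec:PD}

A group $G$ is a \emph{Poincar\'e duality group of dimension $n$} if it is of type $FP$ and $H^*(G;\F G)$ is one-dimensional and concentrated in degree $n$. In that case $H^i(G;V)\cong H_{n-i}(G;V)$ for every $\F G$-module $V$ \cite{Bieri}. The property passes to finite index subgroups. It holds for the fundamental group of any closed aspherical $n$-manifold, orientable or not.

\subsection{Squares of cocycles}
\begin{proposition}\label{prop:square}
Let $G$ be any group, $V$ an $\F G$-module and $s\ge0$. If $H^i(G;V\otimes V)=0$ for all $i\le 2s$, then $H^i(G;V)=0$ for all $i\le s$.
\end{proposition}
\begin{proof}
By induction on $s$ we may assume that $H^i(G;V)=0$ for $i<s$.

Put $W=V\otimes V$, let $\tau$ be the interchange of the factors, and put $\nu=1+\tau$. Then $\nu^2=0$. The map $v\mapsto v\otimes v$ is additive modulo $\im\nu$, and a choice of basis shows that it is an isomorphism of $\F G$-modules
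$$V\cong\ker\nu/\im\nu .$$
For a cochain $w$ with values in $\ker\nu$, write $\bar w$ for the resulting cochain with values in $V$.

Let $B_*$ be the normalized chain complex over $\F$ of the simplicial set $EG$. Put $C^q(-)=\operatorname{Hom}_{\F G}(B_q,-)$. This is an exact functor, and it is zero for $q<0$. Steenrod \cite{Steenrod} constructed natural, and hence $G$-equivariant, maps $\Delta_i:B_*\to B_*\otimes B_*$ of degree $i\ge0$ such that
$$\partial\Delta_i+\Delta_i\partial=(1+\tau)\Delta_{i-1},\qquad\Delta_{-1}=0.$$
On a $q$-simplex $\sigma$ they satisfy $\Delta_q\sigma=\sigma\otimes\sigma$ and $\Delta_i\sigma=0$ for $i>q$.

Let $x\in C^s(V)$ be a cocycle, and put $u_i=(x\otimes x)\circ\Delta_i\in C^{2s-i}(W)$. Then
$$\delta u_i=\nu u_{i-1},\qquad \bar u_s=x,\qquad u_i=0\ \text{ for } i>s.$$
Starting from $w_{-1}=0$, choose $w_i\in C^{2s-i-1}(W)$ for $0\le i\le 2s$ so that
\begin{equation}\label{eq:w}
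\delta w_i=u_i+\nu w_{i-1}.
\end{equation}
This is possible because the right-hand side has degree at most $2s$ and is a cocycle, by the preceding equation and $\nu^2=0$. For degree reasons, $w_{2s}=0$.

We now show, for $i=2s,2s-1,\dots,s$ in turn, that $w_i$ can be changed by a coboundary so that $\nu w_i=0$. Such a change preserves the equations \eqref{eq:w} of index at most $i$, which are the only ones used afterwards.

Suppose $s\le i<2s$ and $\nu w_{i+1}=0$. As $u_{i+1}=0$, we have $\delta w_{i+1}=\nu w_i$. So $\bar w_{i+1}$ is a cocycle of degree $2s-i-2<s$, and hence a coboundary. By exactness of the cochain functor we can write $w_{i+1}=\delta y+\nu z$. Then $\nu w_i=\nu\delta z$, and we replace $w_i$ by $w_i+\delta z$.

At the end $\nu w_s=0$. Reducing \eqref{eq:w} for $i=s$ modulo $\im\nu$ gives $x=\delta\bar w_s$.
\end{proof}

\subsection{Vanishing outside the middle dimension}
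\begin{proposition}\label{prop:middle}
Let $K$ be a special Poincar\'e duality group of dimension $m$.
\begin{enumerate}
\item For every subgroup $H\le K$, we have $\beta_i(H)=0$ when $2i>m$.
\item $\beta_i(K)=0$ when $2i\ne m$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $V=\F K\otimes_{\F H}\D_H$. The double coset formula gives
$$V\otimes V=\bigoplus_{HgH}\F K\otimes_{\F L_g}(\D_H\otimes g\D_H),\qquad L_g=H\cap gHg^{-1}.$$
On each of $\D_H$ and $g\D_H$, the action of $L_g$ extends to a $\D_{L_g}$-module structure. By Shapiro's lemma and Proposition \ref{prop:tor}, $H_i(K;V\otimes V)=0$ for $i>0$. By duality, $H^i(K;V\otimes V)=0$ for $i<m$. Proposition \ref{prop:square} now gives
$$H^s(K;V)=0\quad\text{for } 2s<m.$$
Using duality again, $H_i(H;\D_H)=H_i(K;V)=0$ for $2i>m$. This is (1). For $H=K$ we have $V=\D_K$, and the two vanishing statements together give (2).
\end{proof}

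\subsection{Fibers}
The next lemma is standard.
\begin{lemma}\label{lem:PDfiber}
If a Poincar\'e duality group $G$ of dimension $n$ fibers over $\Z^r$ with fiber $K$, then $K$ is a Poincar\'e duality group of dimension $n-r$. In particular $r\le n$.
\end{lemma}
\begin{proof}
Since $K$ is of type $FP$, its cohomology commutes with direct sums. So $H^q(K;\F G)$ is the $\Z^r$-module induced from the vector space $H^q(K;\F K)$. The cohomology of $\Z^r$ with these coefficients is $H^q(K;\F K)$ in degree $r$ and zero otherwise. The Lyndon--Hochschild--Serre spectral sequence gives $H^q(K;\F K)\cong H^{q+r}(G;\F G)$.
\end{proof}

\section{Increasing the rank of the base}\label{sec:fiber}

\subsection{Novikov homology}
Let $\psi:H\to\mathbb R$ be a homomorphism. The \emph{Novikov ring} $\widehat{\F H}^{\psi}$ consists of the formal sums on $H$ whose support contains only finitely many elements with $\psi\le c$, for each $c$. We quote two results. The first is \cite[Theorem 5.2]{Kielak} over $\mathbb Q$, and \cite[Theorem 5.2]{Fisher} over an arbitrary field.

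\begin{theorem}[Kielak, Fisher]\label{thm:KF}
Let $G$ be a finitely generated RFRS group and $d\ge0$. Let $C_*$ be a chain complex of finitely generated free $\F G$-modules, in nonnegative degrees, with $H_i(\D_G\otimes_{\F G}C_*)=0$ for $i\le d$. Then there are a finite index subgroup $H\le G$ and a nonempty open set $U=-U$ in $H^1(H;\mathbb R)$ such that
$$H_i(\widehat{\F H}^{\psi}\otimes_{\F H}C_*)=0\quad\text{for all } i\le d \text{ and } \psi\in U.$$
\end{theorem}

The second combines Sikorav's criterion, in the form given in \cite[Theorem 5.3]{Fisher}, with \cite{BR}.

\begin{theorem}[Sikorav, Bieri--Renz]\label{thm:S}
Let $L$ be of type $FP_d$ and let $\psi:L\to\Z$ be nonzero. If $\Tor_i^{\F L}(\widehat{\F L}^{\pm\psi},\F)=0$ for $i\le d$ and both signs, then $\ker\psi$ is of type $FP_d$.
\end{theorem}

\subsection{One more circle}
Applied directly to a fiber $K$, these theorems give a virtual fibering of $K$ which may have nothing to do with the ambient group. Inducing up first gives one that extends.

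\begin{proposition}\label{prop:more}
Let $G$ be a finitely generated special group which fibers over $\Z^r$ with fiber $K$. If $\beta_i(K)=0$ for all $i$, then a finite index subgroup of $G$ fibers over $\Z^{r+1}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:betti}(1) we may pass to a finite index subgroup and assume that $G$ is RFRS. Let $d$ be the cohomological dimension of $K$. Choose a resolution $P_*$ of $\F$ by finitely generated free $\F K$-modules, and put $C_*=\F G\otimes_{\F K}P_*$. The complex
$$\D_G\otimes_{\F G}C_*=\D_G\otimes_{\D_K}(\D_K\otimes_{\F K}P_*)$$
is acyclic. Take $H$ and $U$ from Theorem \ref{thm:KF}. Choose a rational point of $U$ and multiply it by a positive integer to get $\psi:H\to\Z$. This does not change the Novikov rings.

Put $L=K\cap H$. Then $P_*$ is also a resolution by finitely generated free $\F L$-modules. Over $\F H$, the complex $C_*$ has the direct summand
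$$\F[HK]\otimes_{\F K}P_*\cong\F H\otimes_{\F L}P_*.$$
Therefore $\Tor_i^{\F L}(\widehat{\F H}^{\pm\psi},\F)=0$ for $i\le d$.

As a right $\F L$-module, $\widehat{\F H}^{\pm\psi}$ is the direct sum of the series supported on $L$ and the series supported off $L$. The first summand is the Novikov ring of $\pm\psi|_L$, so its Tor groups vanish in the same range. If $\psi|_L$ were zero, this summand would be $\F L$, whose $\Tor_0$ is $\F$. Hence $\psi|_L\ne0$.

By Theorem \ref{thm:S}, the group $K'=\ker(\psi|_L)$ is of type $FP_d$. Its cohomological dimension is at most $d$, so it is of type $FP$. Finally, $K'$ is the kernel of the map $H\to (G/K)\times\Z$ given by the projection and $\psi$. The image is free abelian of rank $r+1$.
\end{proof}

\section{Traces and commuting elements}\label{sec:trace}

\subsection{The Hattori--Stallings trace}
We recall some facts from \cite{Stallings} and \cite{Bass}. Let $\Lambda$ be a commutative ring and $E$ a group. An endomorphism of a finitely generated projective $\Lambda E$-module has a trace in $\Lambda E/[\Lambda E,\Lambda E]$, which is the free $\Lambda$-module on the conjugacy classes of $E$. The trace is natural for ring homomorphisms.

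Suppose a $\Lambda E$-module $V$ has a finite resolution by finitely generated projectives, and $\mu$ is an endomorphism of $V$. Lift $\mu$ to the resolution and take the alternating sum of the traces. The result $T(V,\mu)$ depends only on the isomorphism class of the pair $(V,\mu)$.

\subsection{Finding $\Z^2$}
\begin{proposition}\label{prop:flat}
Let $G$ be a group of finite cohomological dimension over $\Z$ which fibers over $\Z^r$ with fiber $K$. If $r\ge2$ and $\chi(K)\ne0$, then $G$ contains $\Z^2$.
\end{proposition}
\begin{proof}
Since $\chi(K)$ may be even, we first change coefficients. Choose $e$ so that $2^e$ does not divide $\chi(K)$, and put $\Lambda=\Z/2^e$. The $\Lambda K$-module $\F K$ is of type $FP_\infty$, because $\F$ is of that type over $\Lambda$. The trivial module $\F$ has a resolution by finite sums of copies of $\F K$, so it too is of type $FP_\infty$ over $\Lambda K$. So is the trivial module $\Lambda$, which is an iterated extension of copies of $\F$. As $K$ has finite cohomological dimension, $\Lambda$ has a finite resolution $P_*$ by finitely generated projective $\Lambda K$-modules.

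Put $\bar P_*=\Lambda\otimes_{\Lambda K}P_*$. This is a finite complex of finitely generated free $\Lambda$-modules. Its reduction mod 2 computes $H_*(K;\F)$, so the alternating sum of its ranks is $\chi(K)$.

\medskip
\textbf{A nonzero Lefschetz number.} Let $g_0\in G$ map to a basis element $t$ of $\Z^r$, and let $E=K\langle g_0\rangle$. This is a normal subgroup of $G$ with $G/E\cong\Z^{r-1}$. The $\Lambda E$-module $V=\Lambda[E/K]=\Lambda[t^{\pm1}]$ has the finite projective resolution $\Lambda E\otimes_{\Lambda K}P_*$. Let $\mu:V\to V$ be multiplication by $t$.

By the comparison theorem for resolutions, there is a chain map $f:P_*\to P_*$ over the identity of $\Lambda$ with $f(ax)=(g_0^{-1}ag_0)f(x)$ for $a\in K$. It induces a chain homotopy equivalence $\bar f$ of $\bar P_*$. The map $b\otimes x\mapsto bg_0\otimes f(x)$ is a lift of $\mu$.

The complex $\bar P_*$ has only finitely many elements, so $\bar f^m$ is homotopic to the identity for some $m\ge1$. Put $T=T(V,\mu^m)$. The image of $T$ under $\Lambda E\to\Lambda[t^{\pm1}]$ is
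$$t^m\sum_i(-1)^i\tr(\bar f_i^{\,m})=\chi(K)\,t^m\ne0 .$$
So there is an element $g\in E$ which maps to $t^m$ and whose conjugacy class in $E$ has nonzero coefficient in $T$.

\medskip
\textbf{The action of the other monodromies.} Conjugation by an element of $G$ is an automorphism of $E$ which induces the identity on $E/K$. Twisting the pair $(V,\mu^m)$ by it gives the same pair. Hence $T$ is invariant under $G$. Since $T$ has finite support, the $E$-conjugacy class of $g$ is fixed by a finite index subgroup $G_0\le G$.

As $r\ge2$, some $h\in G_0$ has infinite order in $G/E$. Write $hgh^{-1}=aga^{-1}$ with $a\in E$. Then $a^{-1}h$ commutes with $g$, and the images of these two elements in $\Z^r$ are linearly independent. They generate a copy of $\Z^2$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\textbf{Proof of Theorem \ref{thm:main}.} By Lemma \ref{lem:betti}(1), the number $j(G)$ does not change when we pass to a finite index subgroup. So we may assume that $G$ is special. Let $s$ be the largest integer such that a finite index subgroup $G'$ fibers over $\Z^s$, and let $K$ be the fiber. This makes sense because $G$ fibers over $\Z^0$, and $s\le n$ by Lemma \ref{lem:PDfiber}. By the same lemma, $K$ is a Poincar\'e duality group of dimension $n-s$.

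By maximality of $s$ and Proposition \ref{prop:more}, some $\beta_l(K)$ is nonzero. Proposition \ref{prop:middle}(2) shows that $n-s=2l$ and that all other Betti numbers of $K$ vanish. Lemma \ref{lem:betti}(3) then gives
$$(-1)^l\chi(K)=\beta_l(K)>0.$$

Clearly $j\ge l$. Conversely, let $H\le G'$ and $i>l$. Then $\beta_i(H\cap K)=0$ by Proposition \ref{prop:middle}(1). Since $H/(H\cap K)$ is a subgroup of $\Z^s$, Lemma \ref{lem:betti}(2) gives $\beta_i(H)=0$. Thus $j=l$ and $r=s$. This proves (1), and (2) follows from Proposition \ref{prop:flat}. \qed

\medskip
\textbf{Proof of Corollary \ref{cor:hopf}.} Here $r=2k-2j$ is even. If $r=0$, then $K$ has finite index in $\pi_1(M)$ and $j=k$, so $(-1)^k\chi(M)>0$.

If $r\ge2$, then $\pi_1(M)$ contains $\Z^2$. An extension of groups of type $FP$ is of type $FP$, so composing with a projection gives virtual fiberings over $\Z^2$ and over $\Z$. By the Wang sequence, a group which fibers over $\Z$ has Euler characteristic zero. Hence $\chi(M)=0$.

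A cubulated hyperbolic group is virtually special \cite{Agol13} and does not contain $\Z^2$, which gives the last assertion. \qed

\medskip
\textbf{Proof of Corollary \ref{cor:four}.} A surface bundle over $T^2$ has Euler characteristic zero. Conversely, if $\chi(M)=0$, then $r=4$ or $r=2$. If $r=4$, then $K$ is finite and torsion-free, so a finite cover of $M$ is homotopy equivalent to $T^4$.

If $r=2$, then $K$ is a $2$-dimensional Poincar\'e duality group over a field, so it is virtually a closed surface group \cite{Bowditch}. Being torsion-free, it is the fundamental group of a closed surface $\Sigma$, and $\chi(\Sigma)<0$. Since $K$ has trivial center, the extension is determined by the map $\Z^2\to\operatorname{Out}(K)$. Since $B\operatorname{Diff}(\Sigma)\simeq B\operatorname{Out}(K)$ \cite{EE}, this map is the monodromy of a $\Sigma$-bundle over $T^2$. The total space is aspherical and has the fundamental group of a finite cover of $M$. \qed

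\medskip
\textbf{Proof of Corollary \ref{cor:hyp}.} Since $G$ does not contain $\Z^2$, we have $r\le1$ and $j=k$. For odd $n$, statement (1) is Theorem \ref{thm:main}(1). For even $n$ it follows from $\chi(M)\ne0$.

In both cases the fiber $K$ has $\beta_i(K)=0$ for $i<k$ and $\beta_k(K)\ne0$. The main theorem of \cite{Fisher} says that a virtually RFRS group of type $FP_d$ virtually maps onto $\Z$ with kernel of type $FP_d$ if and only if its Betti numbers $\beta_i$ vanish for $i\le d$. With $d=k-1$ we obtain a kernel of type $FP_{k-1}$. With $d=k$ we see that this kernel is not of type $FP_k$. For $k=2$ it is finitely generated and not finitely presented. \qed

\begin{example}
Let $L$ be a flag triangulation of $S^{2k-1}$ and $W_L$ the associated right-angled Coxeter group. Its orbifold Euler characteristic is the quantity $\kappa(L)=\sum_\sigma(-1/2)^{\dim\sigma+1}$ of Charney and Davis \cite{CD}, where the sum includes the empty simplex. By Corollary \ref{cor:hopf}, $\kappa(L)=0$ exactly when $W_L$ virtually fibers over $\Z^2$. For a $3$-sphere, this happens exactly when $W_L$ is virtually the group of a surface bundle over $T^2$.
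\end{example}

\begin{remark}
For a special group with a finite classifying space, the usual $L^2$-Betti number $b_i^{(2)}$ is at most $\beta_i$. Indeed, they are the infima of the normalized rational and mod 2 Betti numbers of finite covers \cite{AOS24}. So for a closed aspherical $2k$-manifold with cubulated hyperbolic fundamental group, $b_i^{(2)}$ is nonzero precisely for $i=k$.
\end{remark}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:main}(1) fails in odd characteristic. For each odd prime $p$ there are right-angled Coxeter $7$-manifolds with nonzero mod $p$ homology growth \cite{AOS21}, and this obstructs virtual fibering over $\mathbb F_p$ \cite{AOS24,Fisher}.

Nor can the fiber always be finitely presented. Take one of Davis' Coxeter manifolds \cite{Davis} of odd dimension $n\ge5$ whose universal cover is not simply connected at infinity. Then $r\ge1$, and $K$ is one-ended because it is a Poincar\'e duality group of positive even dimension. If $K$ were finitely presented, the group would be simply connected at infinity \cite{Jackson}.
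\end{remark}

\end{document}
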